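\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{THEOREM}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\C{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\gfr{\mathfrak{g}}
\newcommand\afr{\mathfrak{a}}
\newcommand\mfr{\mathfrak{m}}
\newcommand\qfr{\mathfrak{q}}
\newcommand\Bun{\mathbf{Bun}}
\newcommand\Conn{\mathbf{Conn}}
\newcommand\Higgs{\mathbf{Higgs}}
\newcommand\bU{\mathbf{U}}
\newcommand\bS{\mathbf{S}}
\newcommand\bZ{\mathbf{Z}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
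\newcommand\cW{\mathcal{W}}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Proj{Proj}
\DeclareMathOperator\res{res}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\Kos{Kos}

\title[Natural sheaves on the moduli of connections]{Cohomology of natural sheaves on the moduli of connections on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple simply connected group. On the stack of $G$-bundles with connections on a curve of genus at least two, we compute the cohomology of a line bundle of positive level tensored with an arbitrary evaluation bundle. The higher cohomology vanishes, although it does not for Higgs bundles, and the sections have a presentation by conformal blocks. We also prove that the homogeneous coordinate ring of the moduli of framed connections is generated in degree one, that its relations are quadratic, and that all its higher syzygies are linear.
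\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\Conn$ be the moduli stack of $G$-bundles with connections on a smooth projective curve. It is the fiber over $\lambda=1$ of the stack of $\lambda$-connections, whose fiber over $\lambda=0$ is the stack $\Higgs$ of Higgs bundles. In \cite{Ar2}, D.~Arinkin used spectral curves to describe an open part of this family when $\lambda$ is a formal parameter. The motivation given there is to understand $\Conn$ itself, and in particular the cohomology of its natural coherent sheaves, which had been studied in one case in \cite{Ar1}. This paper addresses that question for $\lambda=1$.

Natural vector bundles on $\Conn$ come in two kinds, both pulled back from the stack $\Bun$ of $G$-bundles. There are the evaluation bundles $T$, attached to points of the curve labelled by representations of $G$, and there are the line bundles $L$, indexed by an integer called the level. On $\Bun$, the cohomology of $L\otimes T$ is understood when the level is positive: the sections are conformal blocks (\cite{BL}, \cite{Fa}, \cite{KNR}, \cite{LS}), and the higher cohomology is given by C.~Teleman's Borel--Weil--Bott theorem \cite{Te}. On $\Higgs$, a line bundle of positive level has no higher cohomology, and its sections are counted by the equivariant Verlinde formula (\cite{HL}, \cite{AGP}).

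Less is known on $\Conn$. If $G$ is a torus, one can use the Fourier transform of G.~Laumon and M.~Rothstein (\cite{La}, \cite{Ro}). For semisimple $G$, the structure sheaf is treated in \cite{FT}, and the geometric Langlands equivalence \cite{GR} expresses the cohomology of evaluation bundles of level zero in automorphic terms. At positive level, the degeneration to $\Higgs$ gives vanishing of higher cohomology when $T$ is trivial. It cannot do so in general, because the corresponding statement on $\Higgs$ is false (Example \ref{ex:Higgs}).

We compute $H^i(\Conn,L\otimes T)$ for every simple simply connected $G$, every positive level, and every $T$. The higher cohomology vanishes (Theorem \ref{th:vanishing}), and $H^0$ is the cokernel of a residue map between spaces built from conformal blocks (Theorem \ref{th:sections}). We then study the projective embedding that $L$ gives to the moduli of framed connections. Its coordinate ring has the property $N_p$ for all $p$ at once (Theorem \ref{th:syzygies}). Connections with poles and non-positive levels are not considered here.

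\begin{remark}
Several ideas are borrowed. Expressing functions on a space of global sections through local data at moving points is the principle behind the chiral homology of A.~Beilinson and V.~Drinfeld \cite{BD2}; the complex $C$ of Section \ref{sc:complexes} is a simplified relative of their complex. The argument that replaces $\Bun$ by a substack of finite type follows \cite{TW}, \cite{FT}, and Teleman's appendix to \cite{HL}. The study of syzygies through ideals of diagonals is due to M.~Green \cite{Gr}.
\end{remark}

\subsection{Conventions and notation}
We work over $\C$. Throughout, $X$ is a connected smooth projective curve of genus $g\ge2$, and $\Omega=\Omega_X$. The group $G$ is simple and simply connected, $G_{ad}$ is its adjoint group, and $(\,,)$ is the normalized invariant form on its Lie algebra $\gfr$. Representations of $G$ are finite-dimensional. For a $G$-bundle $E$ and a representation $V$, we write $V_E$ for the associated vector bundle and $V_x$ for its fiber at $x\in X$.

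We fix a line bundle $L$ on $\Bun$ of level $k>0$. Pull-backs are omitted from the notation, and tensor products of complexes are derived. A quasi-compact open substack of $\Bun$ is a quotient of a variety by a reductive group, so its cohomology has finite amplitude and commutes with filtered colimits.

\section{Main results}

\subsection{Cohomology of evaluation bundles}
Fix a non-empty finite set $S=\{x_1,\dots,x_l\}\subset X$, and put $U=X-S$.

\begin{definition}
An \emph{evaluation bundle} at $S$ is a vector bundle on $\Bun$ of the form $T=(V_1)_{x_1}\otimes\dots\otimes(V_l)_{x_l}$, where the $V_i$ are representations of $G$.
\end{definition}

Let us recall the cohomology of $L\otimes T$ on $\Bun$. Denote by $\HH_\nu$ the irreducible integrable module of level $k$ over the affine algebra of $\gfr$ whose lowest energy component has highest weight $\nu$. There are finitely many such modules. For a tuple $\mu=(\mu_1,\dots,\mu_l)$ of these weights, put $\HH_\mu=\bigotimes\HH_{\mu_i}$. Let $B_\mu$ be the space of conformal blocks at $S$ for the dual weights. Its dimension is finite and does not depend on the position of the points. A representation $Y$ of the group $G[[t]]^l$ defines a vector bundle on $\Bun$, which depends only on the restriction of $E$ to the formal discs at $S$.

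\begin{theorem}[Teleman \cite{Te}]\label{th:Teleman}
For a finite-dimensional algebraic representation $Y$ of $G[[t]]^l$, there are isomorphisms, functorial in $Y$,
\[
H^i(\Bun,L\otimes Y)\simeq\bigoplus_\mu B_\mu\otimes H^i(G[[t]]^l,\HH_\mu\otimes Y).
\]
\end{theorem}

This is the Borel--Weil--Bott theorem for the scheme of bundles trivialized on the formal discs, descended to $\Bun$. On that scheme, the cohomology of $L$ is $\bigoplus B_\mu\otimes\HH_\mu$, placed in degree zero.

\begin{example}\label{ex:Higgs}
Let $G=\mathrm{SL}_2$ and $V=\Sym^{2k+2}\C^2$. Then $H^1(G[[t]],\HH_0\otimes V)\ne0$, and so $H^1(\Bun,L\otimes V_x)\ne0$. The projection $\Higgs\to\Bun$ has a section, so $H^1(\Higgs,L\otimes V_x)\ne0$ as well.
\end{example}

None of this cohomology survives at $\lambda=1$.

\begin{THEOREM}\label{th:vanishing}
For every evaluation bundle $T$ and every $i>0$,
\[
H^i(\Conn,L\otimes T)=0.
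\]
\end{THEOREM}

To describe the sections, consider the stack of pairs $(E,\nabla)$ in which the connection $\nabla$ is given only on the formal neighborhood of $S$. It is an affine bundle of infinite rank over $\Bun$. Let $W$ be the space of those sections of $L\otimes T$ on this stack that have bounded degree in $\nabla$. Now replace $S$ by $S\cup\{z\}$, keep $T$ the same, and let $z\in U$ vary. We obtain a quasi-coherent sheaf $\cW$ on $U$. We will see in Section \ref{sc:distinct} that
\begin{equation}\label{eq:W}
\begin{split}
W&=\bigoplus_\mu B_\mu\otimes\bigotimes_i(\HH_{\mu_i}\otimes V_i)^G,\\
\cW_z&=\bigoplus_{\mu,\nu}B_{\mu,\nu}\otimes\bigotimes_i(\HH_{\mu_i}\otimes V_i)^G\otimes\HH_\nu^G,
\end{split}
\end{equation}
where $B_{\mu,\nu}$ is the space of blocks at $S\cup\{z\}$. When $z$ is infinitesimally close to $x_i$, the connection at $x_i$ can serve as the connection at $z$. Thus a section of $\cW$ has a Laurent expansion at $x_i$ with coefficients in $W$. Denote by $\res$ the sum of the residues at the points of $S$ (see Section \ref{sc:complexes} for a formula).

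\begin{THEOREM}\label{th:sections}
Restriction to $\Conn$ gives an exact sequence
\[
H^0(U,\cW\otimes\Omega)\xrightarrow{\res}W\to H^0(\Conn,L\otimes T)\to0.
\]
\end{THEOREM}

\begin{remark}
The relations in Theorem \ref{th:sections} can be read as Ward identities for the $G$-invariant fields $\HH_\nu^G$. For simply laced $G$ and $k=1$, the space $\HH_0^G$ is a $W$-algebra. The theorem is thus related to the link between isomonodromic tau functions and conformal blocks studied in \cite{ILT} and \cite{Ga}. We do not use this interpretation.
\end{remark}

\subsection{Equations and syzygies}
Fix $x\in X$, and let $R$ be the moduli space of $G$-bundles with a connection and a trivialization at $x$. By \cite{Si}, $R$ is a quasi-projective scheme whose analytification is isomorphic to that of $\Hom(\pi_1(X,x),G)$. We have $\Conn=R/G$. Consider the graded ring
\[
A=\C\oplus\bigoplus_{q>0}A_q,\qquad A_q=H^0(R,L^q).
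\]
The direct image of $O_R$ on $\Conn$ is a sum of evaluation bundles at $x$. Therefore, Theorem \ref{th:sections} presents $A_1$ as a quotient of $\bigoplus B_\nu\otimes\HH_\nu$.

\begin{THEOREM}\label{th:syzygies}
\begin{enumerate}
\item For every finite subscheme $Z\subset R$, the restriction map $A_1\to H^0(Z,L)$ is surjective.
\item The map $\Sym A_1\to A$ is surjective. For every $p>0$, the graded space $\Tor_p^{\Sym A_1}(A,\C)$ is concentrated in degree $p+1$. In other words, the ideal of relations is generated by quadrics and has a linear resolution.
\end{enumerate}
\end{THEOREM}

\begin{remark}
By the first statement, finitely many sections of $L$ define an injective map from $R$ to a projective space. Hence $L$ is ample on $R$, and $R$ is open in $\Proj A$. In the embedding given by all of $A_1$, any set of distinct points of $R$ is linearly independent. Among projective varieties in a space of finite dimension, only the varieties of minimal degree satisfy the second statement \cite{EG}.
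\end{remark}

\subsection{Organization}
In Section \ref{sc:reduction}, we strengthen Theorem \ref{th:vanishing} by allowing some of the points to move and collide. We reduce this statement and Theorem \ref{th:sections} to a vanishing theorem for connections on formal discs (Theorem \ref{th:formal}), which is proved in Section \ref{sc:formal}. Section \ref{sc:syzygies} contains the proof of Theorem \ref{th:syzygies}.

\section{Reduction of Theorems \ref{th:vanishing} and \ref{th:sections} to formal discs}
\label{sc:reduction}

\subsection{Refinement of Theorem \ref{th:vanishing}}
Let $(y_1,\dots,y_n)$ denote a variable point of $X^n$, where $n\ge0$. A \emph{moving evaluation bundle} is a vector bundle on $\Bun\times X^n$ of the form
\[
T=T_0\otimes(V'_1)_{y_1}\otimes\dots\otimes(V'_n)_{y_n},
\]
where $T_0$ is an evaluation bundle at $S$ and the $V'_i$ are representations of $G_{ad}$.

\begin{theorem}\label{th:moving}
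Let $T$ be a moving evaluation bundle and $B\subset X^n$ an affine open set. Then $H^i(\Conn\times B,L\otimes T)=0$ for $i>0$.
\end{theorem}

Theorem \ref{th:vanishing} is the case $n=0$. The general case is needed in Section \ref{sc:syzygies}. It is not a formal consequence of the case $n=0$, because the cohomology is not coherent over $B$.

\subsection{Truncation}
Let $P=R\Gamma(X,\gfr_E)[1]$ be the tangent complex of $\Bun$. The stack $\Higgs=T^*\Bun$ has dimension $2\dim\Bun$ \cite[Section 2]{BD1}. Locally on $\Bun$, the sum of the complexes $\Sym^mP$ is the Koszul complex of the equations of $\Higgs$. Hence
\begin{equation}\label{eq:good}
\Sym^mP\text{ has cohomology only in degree zero.}
\end{equation}

Let $B$ be a smooth affine variety, and let $Y$ be a filtered union of vector bundles on $\Bun\times B$. Let $\Xi$ be a finite set of weights of $G$. We say that $Y$ has \emph{weights in $\Xi$} if the following holds. Whenever $E$ is induced from a standard Levi subgroup $M$ and $\eta$ is a cocharacter of the center of $M$, the weights of $\eta$ on the fibers of these vector bundles over $E$ belong to $\langle\Xi,\eta\rangle$.

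\begin{lemma}\label{lm:truncation}
Given $\Xi$, there is a quasi-compact open substack $\bU\subset\Bun$, containing the image of $\Conn$, such that the restriction
\[
R\Gamma(\Bun\times B,L\otimes Y\otimes\Sym^mP)\to R\Gamma(\bU\times B,L\otimes Y\otimes\Sym^mP)
\]
is an isomorphism for all $m\ge0$ and all $Y$ with weights in $\Xi$. If $Y$ is a vector bundle, the cohomology is finitely generated over $O(B)$.
\end{lemma}

\begin{proof}
We use the Harder--Narasimhan stratification, as in \cite{TW}. A stratum $\bS_\xi$ is indexed by a dominant rational coweight $\xi$. It parametrizes bundles over a parabolic subgroup, with Lie algebra $\qfr$ and Levi quotient $M$, such that the induced $M$-bundle is semistable of slope $\xi$. Its normal bundle is $\cN=H^1(X,(\gfr/\qfr)_E)$. The cohomology with supports in $\bS_\xi\times B$ has an exhaustive filtration whose quotients are shifts of
\begin{equation}\label{eq:stratum}
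R\Gamma(\bS_\xi\times B,L\otimes Y\otimes\Sym^mP\otimes\Sym^j\cN\otimes\det\cN),\qquad j\ge0.
\end{equation}
Let $\eta$ be a dominant cocharacter of the center of $M$. Its weights on the nilradical of $\qfr$ are non-negative, so the direct image from $\bS_\xi$ to the stack of $M$-bundles does not raise weights. Therefore, \eqref{eq:stratum} vanishes if all weights of $\eta$ on the coefficients, at $M$-bundles, are negative.

Choose a simple root $\alpha_0$ for which $d=\langle\alpha_0,\xi\rangle$ is maximal, and suppose that $d>2g-2$. Let $\eta$ be the least positive multiple of the corresponding fundamental coweight that is a cocharacter. For a semistable $M$-bundle $E$, the bundle $\gfr_E$ is a sum of semistable bundles, and a root $\alpha$ contributes the slope $\langle\alpha,\xi\rangle$. This slope is at least $d$ if $\langle\alpha,\eta\rangle>0$. So the part of $\gfr_E$ of positive weight has no $H^1$, and the part of negative weight has no $H^0$.

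It follows that the part of $P$ of positive weight is a vector bundle placed in degree $-1$. Its symmetric powers are exterior powers. By the Riemann--Roch formula, the weights of $\Sym^mP$ are at most
\[
\sum_{\langle\alpha,\eta\rangle>0}\langle\alpha,\eta\rangle(\langle\alpha,\xi\rangle+1-g),
\]
whatever $m$ is. The weights of $\cN$ are non-positive, and $\det\cN$ has weight
\[
-\sum_{\langle\alpha,\eta\rangle>0}\langle\alpha,\eta\rangle(\langle\alpha,\xi\rangle+g-1).
\]
The sum of these two numbers is negative. The weights of $Y$ are bounded in terms of $\Xi$. Finally, $L$ has weight $-k(\eta,\xi)$, which tends to $-\infty$ as $d$ grows. Thus \eqref{eq:stratum} vanishes for $\xi$ outside a finite set that depends only on $\Xi$. Let $\bU$ be a quasi-compact open union of strata that contains the exceptional strata and the image of $\Conn$. Adding the remaining strata one at a time does not change the cohomology.

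For the last claim, take $\eta$ to be a positive multiple of $\xi$. Now the weights on $\cN$ and on the dual of the nilradical are strictly negative. So only finitely many $j$ contribute, and each contributes the cohomology of a perfect complex on the product of $B$ with a stack of semistable $M$-bundles. That stack has a projective good moduli space.
\end{proof}

\subsection{}
Let $D=S+y_1+\dots+y_n$, a family of divisors on $X$ over $X^n$. Denote by $\bZ_n$ the stack of triples $(E,y,\nabla)$, where $y\in X^n$ and $\nabla$ is a connection on the restriction of $E$ to the formal neighborhood of $D$. It is affine over $\Bun\times X^n$. Let $\cF_n$ be its algebra of functions, and $\cF_n^{\le m}\subset\cF_n$ the subsheaf of polynomials of degree at most $m$ in $\nabla$. The residue pairing identifies the associated graded algebra with the symmetric algebra of the space of polar parts $\gfr_E(\infty D)/\gfr_E$.

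The sheaf $\cF_n^{\le m}$ is the union of the vector bundles $\cF_n^{\le m,a}$ formed by the polynomials that depend only on the restriction of $\nabla$ to $aD$. Its weights are sums of at most $m$ roots. We will use three structures on these sheaves:
\begin{itemize}
\item The restriction of $\cF_n$ to a divisor $y_n=y_i$ or $y_n=x_i$ is $\cF_{n-1}$.
\item Forgetting the point $y_n$ gives a map from the pull-back of $\cF_{n-1}$ to $\cF_n$. It becomes the identity on these divisors.
\item The formal neighborhood of $D$ does not change under infinitesimal motions of $y$. So $\cF_n^{\le m}$ has a flat connection along $X^n$. Parallel transport by $\nabla$ extends it to a connection on $T\otimes\cF_n$, which raises the degree by at most one.
\end{itemize}

Let $\pi:\Bun\times X^n\to X^n$ be the projection. For a moving evaluation bundle $T$, put
\[
\cW^i_n(T)=\varinjlim_mR^i\pi_*(L\otimes T\otimes\cF_n^{\le m}).
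\]
By Lemma \ref{lm:truncation}, these sheaves are quasi-coherent. If $T$ is an evaluation bundle at $S$, then $W=\cW^0_0(T)$ and $\cW=\cW^0_1(T)|_U$ in the notation of Theorem \ref{th:sections}. Here the moving point carries the trivial representation.

\begin{theorem}\label{th:formal}
We have $\cW^i_n(T)=0$ for all $i>0$ and all moving evaluation bundles $T$.
\end{theorem}

The proof is postponed to Section \ref{sc:formal}. In the rest of this section, we derive Theorems \ref{th:moving} and \ref{th:sections} from it.

\subsection{Two complexes}\label{sc:complexes}
Since $\Conn$ is affine over $\Bun$, we regard $O_\Conn$ as a sheaf on $\Bun$. Fix an affine open set $B\subset X^n$. We will construct maps of complexes on $\Bun\times B$
\begin{equation}\label{eq:KC}
K\to C\to O_\Conn.
\end{equation}
The complex $K$ is close to being a resolution of $O_\Conn$, while the terms of $C$ are covered by Theorem \ref{th:formal}.

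For $j\ge0$, introduce additional points $z_1,\dots,z_j\in U$ and put
\[
C^{-j}=\Gamma(U^j,\cF_{n+j}\otimes\Omega^{\boxtimes j}).
\]
If $t$ is a local coordinate at $x\in S$ and $f$ is a local section of $\cF_{n+j}$, set
\[
\res_{z_i=x}\bigl(f\,t(z_i)^{-a-1}dt(z_i)\bigr)=\frac1{a!}\,\frac{\partial^af}{\partial t(z_i)^a}\Big|_{z_i=x}.
\]
The sum over $x\in S$ is a map $\res_i:C^{-j}\to C^{-j+1}$. Sections of $C^{-j}$ have no poles along the diagonals, so residues in different variables commute. Hence $\sum(-1)^{i-1}\res_i$ is a differential. The restriction map $C^0=\cF_n\to O_\Conn$ kills the image of $C^{-1}$ by the residue theorem. This gives the second map in \eqref{eq:KC}.

The possible values of a connection at a point $z$ form a torsor over $\gfr_z\otimes\Omega_z$. Tensoring the space of affine functions on this torsor with $\Omega_z$, we obtain a vector bundle $\afr$ on $\Bun\times X$ and an exact sequence
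\[
0\to\Omega\to\afr\to\gfr_E\to0.
\]
Clearly $\afr\subset\cF_1^{\le1}\otimes\Omega$, so we have a map $\res:\Gamma(U,\afr)\to\cF_0$. Let $K$ be its Koszul complex:
\[
K^{-j}={\textstyle\bigwedge^j}\Gamma(U,\afr)\otimes\cF_0.
\]
The first map in \eqref{eq:KC} is
\[
\zeta_1\wedge\dots\wedge\zeta_j\otimes f\mapsto\frac1{j!}\sum_\sigma\operatorname{sgn}(\sigma)\,\zeta_{\sigma(1)}(z_1)\cdots\zeta_{\sigma(j)}(z_j)f.
\]
It commutes with the differentials, because only one factor of each product depends on a given $z_i$.

Finally, let $K_m\subset K$ be the subcomplex with terms $\bigwedge^j\Gamma(U,\afr)\otimes\cF_0^{\le m-j}$. Let $C_m\subset C$ be the subcomplex formed by the polynomials of degree at most $m$ in the terms with $j\le m$. Both are bounded, and $K_m$ maps to $C_m$.

\begin{lemma}\label{lm:K}
\begin{enumerate}
\item The complex $K_m$ has a finite filtration whose quotients are quasi-isomorphic to complexes $\Sym^iP\otimes\bigwedge^j\Gamma(U,\Omega)[j]$.
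\item We have $\cH^{-j}(K)\simeq O_\Conn\otimes\bigwedge^j\Gamma(U,\Omega)$. For $j=0$, the isomorphism is induced by \eqref{eq:KC}.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\res$ vanishes on $\Gamma(U,\Omega)$, so it factors through a map $\Gamma(U,\gfr_E)\to\cF_0$. Let $K'$ be the Koszul complex of the latter. Then $K$ is filtered with quotients $K'\otimes\bigwedge^j\Gamma(U,\Omega)[j]$. The filtration of $K'$ by degree has as its quotients the symmetric powers of
\[
\bigl[\Gamma(U,\gfr_E)\to\gfr_E(\infty S)/\gfr_E\bigr]\simeq P.
\]
This proves (1). By \eqref{eq:good}, it also shows that $K'$ has cohomology only in degree zero.

Locally on $\Bun$, choose a connection $\nabla_U$ on $E|_U$. The image of $\zeta\in\Gamma(U,\gfr_E)$ in $\cF_0$ is the function $\nabla\mapsto\res(\zeta,\nabla-\nabla_U)$. By Serre duality, all these functions vanish if and only if $\nabla-\nabla_U$ extends to $U$, that is, if and only if $\nabla$ extends to $X$. This holds over any base, so $\cH^0(K')=O_\Conn$. The filtration of $K$ splits locally on $\Bun$, and (2) follows.
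\end{proof}

\begin{remark}
The filtration by degree is the degeneration of connections to Higgs fields through $\lambda$-connections. We use it to identify the cohomology sheaves of $K$ and to control the unstable strata. No vanishing theorem on $\Higgs$ is used.
\end{remark}

\begin{proof}[Proof of Theorems \ref{th:moving} and \ref{th:sections}]
For a complex $\cG$ on $\Bun\times B$, write
\[
h^i(\cG)=H^i(\Bun\times B,L\otimes T\otimes\cG).
\]
From \eqref{eq:KC} we obtain maps
\begin{equation}\label{eq:factor}
\varinjlim h^i(K_m)\to\varinjlim h^i(C_m)\to H^i(\Conn\times B,L\otimes T).
\end{equation}

Consider the middle term. For fixed $j$, the colimit of $h^i(C_m^{-j})$ equals
\[
\Gamma(B\times U^j,\cW^i_{n+j}(T)\otimes\Omega^{\boxtimes j}),
\]
which is zero for $i>0$ by Theorem \ref{th:formal}. Apply this to the subcomplexes $C_m^{\ge-J}$, and take the colimit first over $m$ and then over $J$. We find that the middle term of \eqref{eq:factor} is the cohomology of the complex
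\begin{equation}\label{eq:CW}
\dots\to\Gamma(B\times U,\cW^0_{n+1}(T)\otimes\Omega)\xrightarrow{\res}\Gamma(B,\cW^0_n(T)),
\end{equation}
whose last term has degree zero. In particular, it vanishes for $i>0$.

Now consider the first term. By Lemmas \ref{lm:truncation} and \ref{lm:K}(1), a single quasi-compact open substack $\bU$, containing the image of $\Conn$, computes $h^i(K_m)$ for all $m$. Hence
\[
\varinjlim h^i(K_m)=H^i(\bU\times B,L\otimes T\otimes K).
\]
Let $c\ge0$ be the least integer such that $H^i(\Conn\times B,L\otimes T)=0$ for all $i>c$. By Lemma \ref{lm:K}(2), the cohomology of $L\otimes T\otimes\tau_{\le-1}K$ on $\bU\times B$ lies in degrees at most $c-1$. Therefore, the composition \eqref{eq:factor} is an isomorphism for $i=c$. If $c>0$, it factors through zero, which contradicts the choice of $c$. So $c=0$, and Theorem \ref{th:moving} is proved.

Take $n=0$ and $i=0$. The middle term of \eqref{eq:factor} is the cokernel of $\res$ in \eqref{eq:CW}. Since $K^0=C^0$, the projection of $W$ onto this cokernel factors through the first term. So the first map in \eqref{eq:factor} is surjective. The composition is an isomorphism, and hence so is the second map. This is Theorem \ref{th:sections}.
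\end{proof}

\section{Connections on formal discs: Theorem \ref{th:formal}}
\label{sc:formal}

\subsection{Distinct points}\label{sc:distinct}
Let $X^n_\circ\subset X^n$ be the complement of the divisors $y_i=y_j$ and $y_i=x_j$.

\begin{lemma}\label{lm:distinct}
The sheaf $\cW^i_n(T)$ vanishes on $X^n_\circ$ for $i>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:truncation}, $\cW_n^i(T)$ is the colimit over $m$ and $a$ of the $i$-th cohomology sheaves of the complexes $R\pi_*(L\otimes T\otimes\cF_n^{\le m,a})$. By the same lemma, these complexes are perfect and commute with base change. Theorem \ref{th:Teleman} shows that the cohomology of their fibers has constant dimension on $X^n_\circ$. So on $X^n_\circ$ their cohomology sheaves are vector bundles and commute with base change.

Let us compute the colimit in the fiber over a point of $X^n_\circ$. The group $G[[t]]$ acts transitively on the space of connections on the trivial bundle over the formal disc, and the stabilizer of the trivial connection is $G$. The quotient $G[[t]]/G$ is affine, so Shapiro's lemma gives
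\[
H^i\bigl(G[[t]],\HH_\nu\otimes V\otimes O(G[[t]]/G)\bigr)=H^i(G,\HH_\nu\otimes V).
\]
This is zero for $i>0$, and it is $(\HH_\nu\otimes V)^G$ for $i=0$. By Theorem \ref{th:Teleman}, the closed fibers of $\cW_n^i(T)$ on $X^n_\circ$ vanish for $i>0$. A countable colimit of vector bundles with this property is zero: a local section that dies at a very general point at some stage of the colimit dies identically at that stage.
\end{proof}

For $i=0$, the same computation proves \eqref{eq:W}.

\subsection{Inserting two currents}
Fix a point of $X^n$. Choose an affine open set $X'\subset X$ that contains $S$ and the coordinates of this point and that has an \'etale function $t$. Let $B\subset(X')^n$ be an affine neighborhood of the point. We will use two more moving points $(w,z)$. They range over the affine open set $Q\subset X'\times X'$ obtained by removing all components of the divisor $t(w)=t(z)$ other than the diagonal. Denote by $\kappa\in\gfr\otimes\gfr$ the tensor dual to the invariant form.

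\begin{lemma}\label{lm:currents}
For every $s\in\Gamma(B,\cW^0_n(T))$, there is a section
\[
s'\in\Gamma\bigl(B\times Q,\cW^0_{n+2}(T\otimes\gfr_w\otimes\gfr_z)\bigr)
\]
whose restriction to the diagonal $w=z$ is $s\otimes\kappa$.
\end{lemma}

\begin{proof}
Put $f(z)=\prod_q(t(z)-t(q))$, where $q$ runs over $x_1,\dots,x_l,y_1,\dots,y_n$. Let us first work over the open set $f(w)f(z)\ne0$. There the divisor $w+z$ is disjoint from $D$.

Pull $s$ back to the stack on which $E$ is, in addition, trivialized on the formal neighborhood of $w+z$. The Lie algebra of $\gfr$-valued functions on this neighborhood with poles along $w+z$ acts on this stack by regluing $E$. Regluing does not change $E$ near $D$, so the action lifts to $T\otimes\cF_n^{\le m}$. The Kac--Moody central extension acts on $L$ at level $k$ (see \cite{BL}, \cite{LS}, \cite{FB}). Functions without poles annihilate $s$.

For $a\in\gfr$, write $[a]_w$ for the operator given by $a/(t-t(w))$, and define $[a]_z$ in the same way. These operators are regular in $(w,z)$. For $w\ne z$, the neighborhood splits into two discs. Let $J_a(w)$ be the part of $[a]_w$ that is supported on the disc at $w$, and similarly for $z$. Then $J_a(w)s=[a]_ws$ and $J_b(z)s=[b]_zs$. The remaining part of $[a]_w$ is regular on the disc at $z$, and the commutation relations give
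\begin{equation}\label{eq:OPE}
J_a(w)J_b(z)s=[a]_w[b]_zs+\frac{[[a,b]]_zs}{t(w)-t(z)}\pm\frac{k(a,b)\,s}{(t(w)-t(z))^2}.
\end{equation}

Now let $d+\alpha\,dt$ be a connection on the neighborhood of $w+z$. A change of trivialization $h$ transforms $J_a(w)$ according to the value $h(w)$, up to a regular current and the scalar $\pm k(a,h^{-1}\partial_th(w))$. For the appropriate sign $\epsilon$, this scalar cancels in $J_a(w)+\epsilon k(a,\alpha(w))$. Treating $\alpha$ as an independent variable, consider
\[
(t(w)-t(z))^2\bigl(J_a(w)+\epsilon k(a,\alpha(w))\bigr)\bigl(J_b(z)+\epsilon k(b,\alpha(z))\bigr)s.
\]
As a bilinear function of $a$ and $b$, this expression descends to a section of $L\otimes T\otimes\gfr_w\otimes\gfr_z$ on $\bZ_{n+2}$, of bounded degree in the connection. By \eqref{eq:OPE}, it is regular along $w=z$ and equals $\pm k\,s\otimes\kappa$ there. Since $k\ne0$, the lemma holds over the set $f(w)f(z)\ne0$.

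Multiply the resulting section by $(f(w)f(z))^N$ for large $N$. By quasi-coherence, the product extends to a section $s''$ over $B\times Q$, and its restriction to the diagonal is $f(z)^{2N}s\otimes\kappa$. The vector field $\partial=\partial/\partial t(w)+\partial/\partial t(z)$ acts on our sheaf through the connection along $X^{n+2}$. It is tangent to the diagonal, and it annihilates $s\otimes\kappa$. Moreover, $f(z)^{2N}$ is a monic polynomial in $t(z)$, of degree $e=2N(l+n)$. Hence $s'=\partial^es''/e!$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{th:formal}}

\begin{proposition}\label{pp:lift}
Let $q$ be one of the points $x_1,\dots,x_l,y_1,\dots,y_{n-1}$, and let $\Delta\subset X^n$ be the divisor $y_n=q$. Then the restriction map $\cW^0_n(T)\to\cW^0_{n-1}(T|_\Delta)$ is a surjection of sheaves.
\end{proposition}

\begin{proof}
Let us first explain how to move one copy of $\gfr$ away from $q$. Suppose that $s$ is a local section of a sheaf $\cW^0(T'\otimes\gfr_q)$. Take $s'$ from Lemma \ref{lm:currents}, restrict it to $z=q$, and contract $\gfr_z$ with $\gfr_q$ using the invariant form. The result is a section of $\cW^0(T'\otimes\gfr_w)$, defined near $w=q$. Its restriction to $w=q$ is the contraction of $s\otimes\kappa$, which is $s$.

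Every irreducible representation of $G_{ad}$ is a direct summand of some $\gfr^{\otimes b}$. So we may assume that $V'_n=\gfr^{\otimes b}$. If $b=0$, a section over $\Delta$ is lifted by forgetting the point $y_n$. If $b>0$, we move the $b$ copies of $\gfr$ from $q$ to new points $w_1,\dots,w_b$, one after another, and then restrict to $w_1=\dots=w_b=y_n$.
\end{proof}

We now prove Theorem \ref{th:formal} by induction on $n$. The case $n=0$ is contained in Lemma \ref{lm:distinct}. Let $\Delta$ be a component of $X^n-X^n_\circ$, and $u$ a local equation of $\Delta$. Then $T|_\Delta$ is a moving evaluation bundle on $\Bun\times X^{n-1}$, and we have an exact sequence
\[
\cW_n^{i-1}(T)\to\cW_{n-1}^{i-1}(T|_\Delta)\to\cW^i_n(T)\xrightarrow{u}\cW^i_n(T).
\]
For $i>1$, the second term vanishes by induction. For $i=1$, the first map is surjective by Proposition \ref{pp:lift}. So $u$ acts injectively on $\cW_n^i(T)$ for all $i>0$. On the other hand, by Lemma \ref{lm:distinct}, each local section of this sheaf is annihilated by a product of such equations. Therefore, $\cW_n^i(T)=0$. \qed

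\section{Proof of Theorem \ref{th:syzygies}}
\label{sc:syzygies}

\subsection{}
In this section, $U=X-\{x\}$, and we fix a second point $x'\in U$. Consider a power $R^r$. The letter $\cL$ stands for any line bundle $L^{q_1}\boxtimes\dots\boxtimes L^{q_r}$ with all $q_i>0$. A representation $V$ of $G_{ad}^r$ gives a vector bundle $V_E$ on $R^r\times X$, with a connection along $X$.

\begin{lemma}\label{lm:Kunneth}
Let $\cG$ be a tensor product of sheaves on $R^r$ of the forms $V_{x'}$ and $\Gamma(U,V_E\otimes F)$, where the $V$ are representations of $G_{ad}^r$ and the $F$ are vector bundles on $U$. Then $H^i(R^r,\cL\otimes\cG)=0$ for $i>0$.
\end{lemma}

\begin{proof}
The direct image of $O_R$ on $\Conn$ is a sum of evaluation bundles at $x$. Hence Theorem \ref{th:moving}, for $S=\{x,x'\}$ and any positive level, remains true with $R$ in place of $\Conn$. We may assume that each $V$ is an external product. By the K\"unneth formula, $R\Gamma(R^r,\cL\otimes\cG)$ is then the derived tensor product over $O(U^n)$ of a projective module and of $r$ complexes $R\Gamma(R\times U^n,L^{q_i}\otimes T_i)$, where the $T_i$ are moving evaluation bundles. These complexes have no cohomology in positive degrees, so neither does their product.
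\end{proof}

Define a sheaf $N(V)$ on $R^r$ by the exact sequence
\begin{equation}\label{eq:N}
0\to\Gamma(U,V_E(-x'))\xrightarrow{\nabla}\Gamma(U,V_E\otimes\Omega)\to N(V)\to0.
\end{equation}
It is the de Rham cohomology of the pair $(U,x')$ with coefficients in $V_E$. This cohomology is concentrated in degree one on every fiber. So $N(V)$ is a vector bundle of rank $2g\dim V$, and \eqref{eq:N} stays exact after any base change. Call a vector bundle on $R^r$ \emph{admissible} if it is a direct summand of a tensor product of bundles $V_{x'}$ and $N(V)$. By Lemma \ref{lm:Kunneth} and \eqref{eq:N},
\begin{equation}\label{eq:admissible}
H^i(R^r,\cL\otimes N)=0\quad\text{for $i>0$ and admissible $N$.}
\end{equation}

\subsection{Equations of the diagonal}
Let $E_1$ and $E_2$ be the two bundles with connections parametrized by $R\times R$. Take $V=(\End\gfr)^*$, so that $V_E$ is dual to $\Hom(\gfr_{E_1},\gfr_{E_2})$. The trivializations at $x$ give an element of the fiber of $\Hom(\gfr_{E_1},\gfr_{E_2})$ at $x$, and it extends to a horizontal section $\phi$ on the formal disc. Define
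\[
e:N(V)\to O_{R\times R},\qquad e(\omega)=\res_x\langle\omega,\phi\rangle.
\]
Let $\Kos$ be the Koszul complex of $e$, and $\Delta'\subset R\times R$ its zero scheme. Write $\End\gfr=\gfr\oplus\mfr$ as a representation of the diagonal copy of $G_{ad}$.

\begin{lemma}\label{lm:diagonal}
\begin{enumerate}
\item The diagonal $\Delta$ is open and closed in $\Delta'$, and the projections $\Delta'\to R$ have finite fibers.
\item Each sheaf $\cH^{-i}(\Kos)$ has a finite filtration whose quotients are of the form $N\otimes O_{\Delta'}$ with $N$ admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\pi_1(X-\{x'\},x)$ is free on $2g$ generators. Let $\delta$ be a loop around $x'$. Analytically, $R$ is the subspace of $G^{2g}$ given by $\rho(\delta)=1$. It is a local complete intersection of codimension $\dim G$, because $\dim\Conn\le\dim\Higgs=(2g-2)\dim G$.

By Poincar\'e duality, $N(V)^*$ is analytically the cohomology of the pair $(X-\{x'\},x)$ with coefficients in $\Hom(\gfr_{E_1},\gfr_{E_2})$. This is the space $(\End\gfr)^{2g}$ of cocycles on the free group. Up to a non-zero constant, $e$ is the cocycle
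\[
e(\gamma)=\Ad(\rho_2(\gamma)\rho_1(\gamma)^{-1})-1.
\]
This formula makes sense on all of $G^{2g}\times G^{2g}$. There the zero scheme of $e$ is the disjoint union of the translates of the diagonal by the finite group $Z(G)^{2g}$. This group preserves $R$, and (1) follows.

Over $\Delta'$, the map $\phi$ extends to a horizontal isomorphism of bundles of Lie algebras. Hence $N(V)|_{\Delta'}=N(\gfr^*)\oplus N(\mfr^*)$. Restriction of Koszul cycles to $\Delta'$ gives a map $\cH^{-1}(\Kos)\to N(\mfr^*)$. Next, define $\iota:V_{x'}\to N(V)$ by extending a vector to a section over $U$ and applying $\nabla$. We have $e\circ\iota=0$, since exact forms have no residue. We claim that the resulting sequence on $\Delta'$,
\begin{equation}\label{eq:H1}
0\to\gfr^*_{x'}\xrightarrow{\iota}\cH^{-1}(\Kos)\to N(\mfr^*)\to0,
\end{equation}
is exact, and that the product map $\bigwedge^i\cH^{-1}(\Kos)\to\cH^{-i}(\Kos)$ is an isomorphism. These claims imply (2), and they can be checked analytically and locally.

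On $G^{2g}\times G^{2g}$, the $\gfr$-components of $e$ form a regular sequence that generates the ideal of the zero scheme near any of its points. The $\mfr$-components lie in the square of this ideal. So after a change of basis that is the identity on the zero scheme, the $\mfr$-components vanish. Therefore, the cohomology of $\Kos$ is
\[
\Tor^{O_{G^{2g}}}_\bullet(O_R,O_R)\otimes{\textstyle\bigwedge^\bullet}(\mfr^*)^{2g}.
\]
The first factor is the exterior algebra of the conormal bundle of $R$ in $G^{2g}$. This proves the claim about products. It also shows that the last map in \eqref{eq:H1} is surjective and that its kernel is the conormal bundle.

Finally, $\iota$ is dual, up to a constant, to the evaluation of cocycles at $\delta$. To find the class of $\iota(\chi)$ in the conormal bundle, for $\chi\in\gfr^*$, we lift $\iota(\chi)$ to $R\times G^{2g}$ by this formula and apply the Koszul differential. The result is the function $\chi(\Ad\rho_2(\delta)-1)$. As $\chi$ runs over a basis of $\gfr^*$, these functions give a basis of the conormal bundle. So \eqref{eq:H1} is exact.
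\end{proof}

\subsection{Proof of Theorem \ref{th:syzygies}(1)}
For a point $\rho\in R$, let $N_\rho\to O_R$ be the restriction of $e$ to $R\times\{\rho\}$. Its image $J_\rho$ is the ideal of a finite subscheme that contains $\rho$. Consider the truncated Koszul complex
\[
Q_\rho=\bigl[\dots\to{\textstyle\bigwedge^2}N_\rho\to N_\rho\bigr],
\]
with $N_\rho$ in degree zero. The map $Q_\rho\to O_R$ is a quasi-isomorphism outside a finite set.

Given $Z$, choose points $\rho_1,\dots,\rho_m$, with repetitions, such that $J=\prod J_{\rho_i}$ is contained in the ideal of $Z$. Let $Q=\bigotimes Q_{\rho_i}$. By Lemma \ref{lm:Kunneth} and \eqref{eq:N}, the terms of $L\otimes Q$ have no higher cohomology, so $H^1(R,L\otimes Q)=0$. The cone of $Q\to O_R$ has cohomology sheaves of finite length, and the one in degree zero is $O_R/J$. It follows that $H^0(R,L)\to H^0(R,L/JL)$ is surjective, which implies the statement. \qed

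\subsection{Proof of Theorem \ref{th:syzygies}(2)}
Call a bounded above complex $\cG$ on $R^r$ \emph{positive} if
\[
H^i(R^r,\cL\otimes N\otimes\cG)=0
\]
for all $i>0$, all $\cL$, and all admissible $N$. By \eqref{eq:admissible}, the structure sheaf is positive. Positivity is preserved by extensions, direct summands, the shift $[1]$, and tensor products with admissible bundles. Let $I$ be the ideal of $\Delta\subset R\times R$, and $I_{ab}$ its pull-back to $R^r$ from the factors $a\ne b$.

\begin{lemma}\label{lm:positive}
If $\cG$ is positive, so is $I_{ab}\otimes\cG$.
\end{lemma}

\begin{proof}
We pull back all sheaves from the factors $a$ and $b$. Put $\Kos'=\tau_{\le-1}\Kos$. Let $c\ge0$ be the least integer such that the cohomology of all complexes $\cL\otimes N\otimes O_{\Delta'}\otimes\cG$ lies in degrees at most $c$. It exists because $R^r$ has finite cohomological dimension. By Lemma \ref{lm:diagonal}(2), the same bound for $\Kos'$ in place of $O_{\Delta'}$ is $c-1$. The complex $\Kos\otimes\cG$ is positive, because the terms of $\Kos$ are admissible. Now the triangle
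\[
\Kos\to O_{\Delta'}\to\Kos'[1]
\]
gives $c\le\max(0,c-2)$, so $c=0$. Thus $O_{\Delta'}\otimes\cG$ and $\Kos'\otimes\cG$ are positive.

Let $I'$ be the ideal of $\Delta'$. Write $\Kos$ as the cone of a map $Q\to O$, where $Q$ is the truncated Koszul complex. The terms of $Q$ are admissible and lie in non-positive degrees. The map factors through $I'$, and the cone of $Q\to I'$ is $\Kos'$. Hence $I'\otimes\cG$ is positive. By Lemma \ref{lm:diagonal}(1), $I/I'$ is a direct summand of $O_{\Delta'}$. So $I\otimes\cG$ is positive as well.
\end{proof}

By Theorem \ref{th:syzygies}(1), $L$ is generated by global sections on $R$. Define a flat sheaf $M$ by the exact sequence
\[
0\to M\to A_1\otimes O_R\to L\to0.
\]
Since $L$ has no higher cohomology on $R$, the sheaf $M$ is the derived direct image of $I\otimes(O\boxtimes L)$ under the first projection. The K\"unneth formula over $R$ and Lemma \ref{lm:positive} give
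\[
H^1(R,M^{\otimes j}\otimes L^q)=H^1\bigl(R^{j+1},(L^q\boxtimes L^{\boxtimes j})\otimes I_{12}\otimes\dots\otimes I_{1,j+1}\bigr)=0
\]
for all $j\ge0$ and $q>0$. The same vanishing holds for the direct summand $\bigwedge^jM$.

The component of $\Tor_p^{\Sym A_1}(A,\C)$ of degree $p+q$ is the homology of
\[
{\textstyle\bigwedge^{p+1}}A_1\otimes A_{q-1}\to{\textstyle\bigwedge^p}A_1\otimes A_q\to{\textstyle\bigwedge^{p-1}}A_1\otimes A_{q+1}.
\]
Suppose that $q\ge2$. The kernel of the second map is $H^0(R,\bigwedge^pM\otimes L^q)$. The exact sequence
\[
0\to{\textstyle\bigwedge^{p+1}}M\to{\textstyle\bigwedge^{p+1}}A_1\otimes O_R\to{\textstyle\bigwedge^p}M\otimes L\to0
\]
embeds the homology into $H^1(R,\bigwedge^{p+1}M\otimes L^{q-1})$, which is zero. If $q=0$ and $p>0$, the second map is injective. If $q=1$ and $p=0$, the first map is surjective. So the homology vanishes unless $p=q=0$, or $q=1$ and $p>0$. This completes the proof of Theorem \ref{th:syzygies}. \qed

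\end{document}
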